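\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,esint}
\usepackage{enumerate}
\usepackage[letterpaper,centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.}}{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\allowdisplaybreaks

\begin{document}

\title{Global solutions and free boundaries in the obstacle problem for a higher order fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
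We classify the global solutions with at most quadratic growth of the obstacle problem for $(-\Delta)^s$ in $\R^n$, for every $1<s\le 2$ and every $n$. This range includes the thin and the ordinary obstacle problem for the biLaplacian. All such solutions are convex and explicit. Unless the solution is a polynomial, its contact set is an ellipsoid, a paraboloid, or a cylinder over one of these; for $s>3/2$ it may lie in a hyperplane. This is the higher order counterpart of a theorem of Eberle, Figalli and Weiss. The proof replaces the maximum principle by Riesz potentials, an energy inequality, and a second order thin obstacle problem that appears at infinity. As consequences we obtain the almost convexity of local solutions near the contact set, a thickness criterion for the $C^{1,\alpha}$-regularity of the free boundary when $s<2$, and the structure of the free boundary near every singular point when $s<3/2$.
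\end{abstract}

\noindent{\bf Mathematics Subject Classification:} 35R35, 35R11, 35B08, 35J35, 31B15\\

\noindent{\bf Keywords:} Obstacle problem, Higher order fractional Laplacian, Biharmonic operator, Global solutions, Free boundary regularity.

\tableofcontents

\section{Introduction}

The regularity theory of free boundaries in second order obstacle problems rests on the study of global solutions, which arise as limits of rescalings. For the Laplacian, Caffarelli \cite{C1,C2} showed that global solutions are convex, and that the free boundary is smooth wherever the contact set is thick. Their exact form was determined by Eberle, Figalli and Weiss \cite{EFW}, after earlier work in \cite{Sa,FSa,ESW}: a contact set with interior is a half-space, an ellipsoid, a paraboloid, or a cylinder over one of the last two. These results depend on the maximum principle. Operators of order higher than two do not have one, and to our knowledge even the convexity of global solutions has been unknown for them.

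We consider the obstacle problem for $(-\Delta)^s$ with $1<s\le2$. After subtracting the obstacle it reads
\begin{equation}\label{prb}
v\ge0,\qquad \mu:=(-\Delta)^sv-f\ge0,\qquad \supp\mu\subset\{v=0\}\qquad\text{in }\Omega\subset\R^n .
\end{equation}
Let $L^1_w$ be the space of functions with $\|g\|_w:=\int|g|(1+|x|)^{-n-2s}dx<\infty$.

\begin{definition}
A \emph{solution} in $\Omega$ is a function $v\in L^1_w\cap C(\Omega)$ that satisfies \eqref{prb} in the sense of distributions, with $f\in L^\infty(\Omega)$. Its \emph{contact set} is $\Lambda=\{v=0\}\cap\Omega$ and its \emph{free boundary} is $\Gamma=\partial\{v>0\}\cap\Omega$. A \emph{global solution} is a solution with $\Omega=\R^n$ and $f=0$.
\end{definition}

For $s=2$, solutions are $C^{1,1}$ by work of Frehse \cite{F}; see also Caffarelli and Friedman \cite{CF}. Schild \cite{Sc} proved the same for thin obstacles, which corresponds to $s=3/2$. Danielli, Haj Ali and Petrosyan \cite{DHP} obtained $C^{1,1}_{\rm loc}\cap H^{1+s}_{\rm loc}$-regularity for all $1<s<2$. If $u$ is one of their minimizers and $\psi$ is a smooth obstacle, then $u-\psi$ is locally a solution in our sense. Much less is known about the free boundary. For $s=2$ there are planar results in \cite{CF}, and Aleksanyan \cite{Al} treated almost one-dimensional solutions whose positivity set is an NTA domain. The description of blow-ups and of free boundary points is listed as open in \cite{Al,DH}.

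By the $C^{1,1}$ estimate, the rescalings $r_j^{-2}v(x_j+r_jx)$ at contact points $x_j$ converge, along a subsequence, to a global solution with \emph{quadratic growth}, meaning $v\le C(1+|x|^2)$. We find all such solutions. Call $a=(a_1,\dots,a_m)$ \emph{admissible} if
$$m>2s-2,\qquad a_2,\dots,a_m>0,\qquad a_1\ge0,\quad\text{with } a_1>0\text{ when }s\le 3/2 .$$
For such $a$ put $\omega_a(t)=t^{s-1}\prod_{i=1}^m(a_i+t)^{-1/2}$ and
\begin{align*}
E_a(x)&=\int_0^\infty\Big(\sum_{i=1}^m\frac{x_i^2}{a_i+t}-1\Big)_+\omega_a(t)\,dt &&(m\le n),\\
F_a(x)&=\int_0^\infty\Big(\sum_{i=1}^m\frac{x_i^2}{a_i+t}-2x_{m+1}-t\Big)_+\omega_a(t)\,dt &&(m<n).
\end{align*}

\begin{theorem}[Classification of global solutions]\label{main}
Let $1<s\le2$ and $n\ge1$. The global solutions with quadratic growth are the nonnegative polynomials of degree at most two and, up to a rigid motion, the functions
$$cE_a+bx_1^2\qquad\text{and}\qquad cF_a+bx_1^2,$$
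where $a$ is admissible, $c>0$, $b\ge0$, and $b=0$ unless $a_1=0$. In particular, they are all convex.
\end{theorem}

The corresponding contact sets are $\{\sum x_i^2/a_i\le1\}$ and $\{\sum x_i^2/a_i\le2x_{m+1}\}$. If $a_1=0$ they lie in the hyperplane $\{x_1=0\}$. The theorem assumes nothing about the contact set. The growth condition cannot be omitted, as $(x_n)_+^{1+s}$ shows.

We mention the closest results for nonlocal operators. For $s<1$, global solutions with compact contact set were studied in \cite{ERW,EY}, and solutions with superquadratic growth in \cite{FY}. Ellipsoids are also known to support the minimizers of Riesz energies with quadratic confinement, in a range of exponents that includes some $s>1$; see \cite{CaS,Fr+}. In that setting the measure $\mu$ is compactly supported, and uniqueness follows from the convexity of the energy. The difficulty in Theorem \ref{main} lies in unbounded contact sets, for which the energy is infinite.

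The first consequence is the analogue of the almost convexity estimate of \cite{C1}.

\begin{corollary}\label{convex}
Let $1<s\le2$. For every $\eps>0$ there is $\delta=\delta(n,s,\eps)>0$ with the following property. If $v$ is a solution in $B_1$ with $\|v\|_w+\|f\|_\infty\le1$, then $D^2v(x)\ge-\eps I$ at every $x\in B_{1/2}$ with $0<\dist(x,\Lambda)<\delta$.
\end{corollary}

Next let $s<2$ and $\alpha=(s-1)/3$. We call $x_0\in\Gamma$ \emph{regular} if, near $x_0$ and in suitable coordinates, $\{v>0\}$ is the region above a $C^{1,\alpha}$ graph, and
$$r^{-1-s}v(x_0+rx)\to b\,(x\cdot e)_+^{1+s}\quad\text{locally uniformly as }r\to0,$$
for some $b>0$ and some unit vector $e$.

\begin{theorem}\label{thick}
Let $1<s<2$. For every $\delta>0$ there is $r_0=r_0(n,s,\delta)>0$ with the following property. Let $v$ be a solution in $B_1$ with $\|v\|_w+\|f\|_\infty\le1$ and $0\in\Gamma$. If
$$\sup_{B_r}v\ge\delta r^2\qquad\text{and}\qquad|\Lambda\cap B_r|\ge\delta|B_r|$$
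for some $r<r_0$, then $0$ is regular.
\end{theorem}

A solution has a second order Taylor expansion at every contact point $x_0$ (Lemma \ref{c11}). We call $x_0$ \emph{singular} if the matrix $D^2v(x_0)$ of this expansion is not zero.

\begin{theorem}\label{structure}
Let $1<s<3/2$ and let $v$ be a solution in $\Omega$.
\begin{enumerate}[i)]
\item The regular points form a relatively open subset of $\Gamma$. Every singular point has a neighborhood in which all free boundary points are regular or singular.
\item The restriction of $D^2v$ to the singular set is continuous. Near a singular point $x_0$, this set lies in a $C^1$ manifold of dimension $\dim\ker D^2v(x_0)$.
\item There is $\alpha_0=\alpha_0(n,s)>0$ such that $v(x)=O(|x-x_0|^{2+\alpha_0})$ at every $x_0\in\Gamma$ that is not singular.
\end{enumerate}
\end{theorem}

These statements fall short of the full dichotomy known for $s<1$ \cite{CSS}. We do not prove that $v$ vanishes to an order higher than $1+s$ at points that are neither regular nor singular. That would require classifying global solutions whose growth lies between $2$ and $1+s$.

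The proof of Theorem \ref{main} starts, as in \cite{EFW}, by writing $v$ as a quadratic form $P$ plus a renormalized potential. We then study $v-P$ at infinity. This is a second blow-down, in the spirit of the second blow-up of Figalli and Serra \cite{FS}. Although the original problem has no maximum principle, the limit problem does: it is either trivial or a second order thin obstacle problem on the kernel of $P$. This leaves two possible profiles at infinity. Given two solutions with the same profile, we use the symmetries of the problem to match finitely many of their moments on one large ball, and we show that the two solutions then coincide. The idea of matching with an explicit solution is used in \cite{ESW,EFW}, where the argument is concluded by comparison. We conclude by linearization.

The sections are arranged in the following way. Section \ref{prelim} collects the potential estimates and the energy inequality. Section \ref{explicit} treats $E_a$ and $F_a$. In Section \ref{quadratic} we extract $P$ and prove an inequality for $\mu$ that is used both at infinity and at singular points. Section \ref{limit} studies the limit problem, and Section \ref{classification} proves Theorem \ref{main} and Corollary \ref{convex}. Section \ref{flat} deals with flat free boundaries. Theorems \ref{thick} and \ref{structure} are proved in Section \ref{fb}.

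We write $\hat x=x/|x|$ and $\|g\|_\rho=\fint_{B_\rho}|g|$. A function has \emph{growth $\gamma$} if $\|g\|_\rho\le C\rho^\gamma$ for all $\rho\ge1$. For a family of functions this means that one constant $C$ works for all of them. We pass to subsequences without changing notation.

\section{Riesz potentials and an energy inequality}\label{prelim}

A solution in $\Omega$, viewed as a function of four more variables, is a solution in $\Omega\times\R^4$. The results of the introduction for the new function imply those for the original one. For Theorem \ref{main}, note that the coordinate directions occurring in $E_a$ or $F_a$ are orthogonal to every direction of invariance. We therefore assume $n\ge5$, and we set
\begin{equation}\label{phi}
d=n+2-2s\in(2,n),\qquad\phi(x)=\frac{|x|^{2-d}}{d-2},\qquad D^2\phi(x)=-\frac{I-d\,\hat x\otimes\hat x}{|x|^d}.
\end{equation}
Let $L$ be the positive multiple of $(-\Delta)^s$ with $L\phi=\delta_0$. From now on we use $L$ in \eqref{prb}. Fix $\chi\in C_0^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$.

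\begin{lemma}\label{rep}
Let $g\in L^1_w$ satisfy $Lg=\mu+f$ in $B_4$ with $\mu\ge0$, and put $N=\|g\|_w+\|f\|_\infty$. Then $\mu(B_3)\le CN$ and, for some $\beta=\beta(s)>0$,
$$g=\phi*(\chi\mu)+\cR,\qquad\|\cR\|_{C^{2,\beta}(B_{3/2})}\le CN .$$
\end{lemma}
\begin{pf}
The bound on $\mu$ follows by testing with a cut-off function. Since $d<n$, we have $\phi*(\chi f)\in C^{2,\beta}$. The function $u=g-\phi*(\chi\mu+\chi f)$ satisfies $Lu=0$ in $B_2$ and $\|u\|_w\le CN$. Let $\zeta\in C_0^\infty(B_{1/4})$ equal $1$ near $0$. Then $L(\zeta\phi)=\delta_0-\omega$, where $\omega$ is smooth and all its derivatives are $O(|x|^{-n-2s})$. Hence $u=u*\omega$ in $B_{3/2}$, which bounds all derivatives of $u$ there.
\end{pf}

The last step and scaling show that a function of growth $\gamma<2s$ with $Lg=0$ in $\R^n$ is a polynomial. A function $g$ as in the lemma has a lower semicontinuous representative, equal everywhere to the limit of its averages on balls, and we always use it. The principle of descent for potentials \cite{L} gives
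\begin{equation}\label{descent}
g(x)\le\liminf_j g_j(x_j)\qquad\text{if } Lg_j\ge0 \text{ in }\R^n,\quad g_j\to g\text{ in }L^1_w,\quad x_j\to x .
\end{equation}

Part i) of the next lemma is the $C^{1,1}$ estimate of \cite{F,CF,Sc,DHP}, in the form that we need. Put
$$K(x,y)=\phi(x-y)-\phi(y)+x\cdot\nabla\phi(y),\qquad d\nu(y)=|y|^{-d}d\mu(y).$$

\begin{lemma}\label{c11}
Let $v$ be a solution in $B_4$, with $N$ and $\cR$ as above.
\begin{enumerate}[i)]
\item $\displaystyle\sup_{x\in B_1}\int|x-y|^{-d}\chi\,d\mu(y)+\|v\|_{C^{1,1}(B_1)}\le CN$.
\item If $v(0)=0$, then for $x\in B_1$
\begin{gather}
v(x)=\int K(x,y)\chi\,d\mu(y)+\cR(x)-\cR(0)-x\cdot\nabla\cR(0),\label{taylor}\\
\Big|\int K(x,y)\chi\,d\mu(y)\Big|\le CN^{1-2/d}\Big(\int\chi\,d\nu\Big)^{2/d}|x|^2.\label{small}
\end{gather}
Moreover $v(x)=\frac12D^2v(0)x\cdot x+o(|x|^2)$, where $D^2v(0)=D^2\cR(0)+\int D^2\phi\,\chi\,d\mu$.
\end{enumerate}
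\end{lemma}
\begin{pf}
Let $x_0\in\Lambda$ with $|x_0|\le5/4$, and let $r<1/4$. Since $\Delta\phi=-(n-d)|x|^{-d}$,
$$0\le\fint_{B_r(x_0)}v-v(x_0)\le CNr^2-cr^2\int_{|y-x_0|>2r}|y-x_0|^{-d}\chi\,d\mu .$$
Letting $r\to0$ bounds the integral in i) at $x_0$. If $x\in B_1$ has a nearest contact point $x_0$ within distance $1/4$, we use $|x_0-y|\le2|x-y|$ for $y\in\Lambda$. Otherwise we use $\mu(B_3)\le CN$. The bound for $D^2v$ now follows from \eqref{phi}.

Formula \eqref{taylor} holds because $v$ and $\nabla v$ vanish at $0$. We have
$$|K(x,y)|\le C|x|^2|y|^{-d}+\phi(x-y)\mathbf 1_{\{|y|\le2|x|\}},$$
and H\"older's inequality together with i) gives
$$\int_{|y|\le2|x|}\phi(x-y)\chi\,d\mu\le CN^{1-2/d}|x|^2\Big(\int_{|y|\le2|x|}\chi\,d\nu\Big)^{2/d}.$$
This proves \eqref{small} and shows that the region $|y|\le2|x|$ contributes $o(|x|^2)$. Dominated convergence in the remaining region yields the expansion.
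\end{pf}

Multiplying a solution by a cut-off function changes $f$ by a bounded function on a smaller set. In local statements we may thus assume that $v$ is nonnegative, compactly supported and $C^{1,1}$ in $\R^n$.

By a \emph{blow-up sequence} we mean a sequence of functions $v_j\ge0$ on $\R^n$, of some growth $\gamma<2s$, that are solutions in $B_{R_j}$ with $R_j\to\infty$ and $\|f_j\|_\infty\to0$. By the two lemmas, a subsequence converges locally uniformly and in $L^1_w$ to a global solution, and the measures $\mu_j$ converge weakly. The convergence is $C^2$ on compact sets that stay away from the supports of the $\mu_j$.

The following energy inequality is our substitute for the maximum principle.

\begin{lemma}\label{cacc}
Let $g\in H^s_{\rm loc}(B_3)\cap L^1_w$, and let $\pi=\pi^+-\pi^-$ be a finite signed measure such that $\langle Lg,\zeta^2g\rangle\le\int\zeta^2d\pi$ for all $\zeta\in C_0^\infty(B_2)$. Then
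\begin{equation}\label{cacc1}
\|g\|_{H^s(B_1)}^2+\pi^-(B_1)\le C\big(\pi^+(B_2)+\|g\|_w^2\big).
\end{equation}
If in addition $s<2$, $g\ge0$ and $\pi\le0$, then
\begin{equation}\label{cacc2}
\pi^-(B_r)\le C(R-r)^{-C}\|g\|_{L^1(B_R)}^2\qquad\text{for }1\le r<R\le2 .
\end{equation}
\end{lemma}
\begin{pf}
Take equally spaced radii $r<r'<r''<R$. Choose cut-off functions $\zeta\in C_0^\infty(B_{r'})$ and $\tilde\zeta\in C_0^\infty(B_R)$ that equal $1$ on $B_r$ and $B_{r''}$ respectively. With $G=\tilde\zeta g$ we have
$$\langle L(\zeta g),\zeta g\rangle=\langle Lg,\zeta^2g\rangle-\langle L(g-G),\zeta^2g\rangle-\tfrac12\langle[\zeta,[\zeta,L]]G,G\rangle .$$
The second difference of $|\xi|^{2s}$ with increments $\eta,\eta'$ is at most $C|\eta||\eta'|(|\xi|+|\eta|+|\eta'|)^{2s-2}$ in absolute value. By the Fourier transform, the last term is therefore bounded by $C(R-r)^{-C}\|G\|^2_{H^{s-1}}$.

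Off the diagonal, the kernel of $L$ is $c|x-y|^{-n-2s}$, with $c>0$ if $1<s<2$ and $c=0$ if $s=2$. So $\langle L(g-G),\zeta^2g\rangle$ is bounded by $C(R-r)^{-C}\|g\|_w^2$, and it is nonnegative when $g\ge0$.

Put $\Phi(r)=\|g\|^2_{H^s(B_r)}+\pi^-(B_r)$. Interpolating $H^{s-1}$ between $H^s$ and $L^1$, we get
$$\Phi(r)\le\tfrac12\Phi(R)+C\pi^+(B_R)+C(R-r)^{-C}\|g\|_w^2 .$$
When $g\ge0$, we may replace $\|g\|_w$ here by $\|g\|_{L^1(B_R)}$. The usual iteration over radii removes the term $\frac12\Phi(R)$.
\end{pf}

If $g$ is continuous and $Lg$ is a measure, mollification shows that we may take $\pi=g\,Lg$. For two global solutions,
\begin{equation}\label{mono}
(v_1-v_2)\,L(v_1-v_2)=-|v_1-v_2|\,(\mu_1+\mu_2)\le0 .
\end{equation}
Hence any sequence of multiples of such differences that has growth $\gamma<2s$ is bounded in $H^s_{\rm loc}$ and precompact in $L^1_w$. Each of its limits $g$ satisfies
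\begin{equation}\label{Hs}
\|g(\rho\,\cdot)\|_{H^s(B_1)}\le C\rho^\gamma\qquad\text{for }\rho\ge1 .
\end{equation}

\section{Ellipsoids and paraboloids}\label{explicit}

For $s=1$, the integral defining $E_a$ comes from the classical formula for the Newtonian potential of an ellipsoid. We verify directly that it gives a solution in our range.

\begin{lemma}\label{examples}
Let $a$ be admissible and $J_i(a)=\int_0^\infty\omega_a(t)(a_i+t)^{-1}dt$. Then $E_a$ and $F_a$ are convex, non-polynomial global solutions with quadratic growth. For either of them, $R^{-2}v(Rx)\to\sum J_i(a)x_i^2$ as $R\to\infty$.
\end{lemma}
\begin{pf}
Admissibility gives $\int\omega_a\,dt/t<\infty$. Both integrands are convex in $x$ and at most $|x|^2\omega_a/t$. This proves convexity, the growth bound and the limit. The zero sets are not affine subspaces, so the functions are not polynomials.

Suppose first that $a_1>0$, and work in $\R^m$. Let $q_t=\sum x_i^2/(a_i+t)$ and $E^r=\int(q_t-r)_+\omega_a\,dt$. For $\lambda>0$,
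$$\int_0^\infty e^{-\lambda r}(q-r)_+dr=\frac{e^{-\lambda q}-1+\lambda q}{\lambda^2},\qquad \omega_a(t)e^{-\lambda q_t}=C_a\,t^{s-1}e^{t\Delta/(4\lambda)}e^{-\lambda q_0}.$$
The operator $(-\Delta)^s$ annihilates quadratic polynomials, and $\int_0^\infty t^{s-1}|\xi|^{2s}e^{-t|\xi|^2/(4\lambda)}dt=\Gamma(s)(4\lambda)^s$. Hence, for every test function $\varphi$,
$$\int_0^\infty e^{-\lambda r}\langle(-\Delta)^sE^r,\varphi\rangle\,dr=C\lambda^{s-2}\int e^{-\lambda q_0}\varphi\,dx,\qquad C>0 .$$
We invert the Laplace transform and set $r=1$. It follows that $(-\Delta)^sE_a$ is a positive multiple of $(1-q_0)^{1-s}\mathbf 1_{\{q_0<1\}}$ if $s<2$, and of $|\nabla q_0|^{-1}$ times the surface measure on $\{q_0=1\}$ if $s=2$. Thus $E_a$ is a global solution.

Next, for $\ell>0$ the function
$$\int_0^\infty\Big(q_t+\frac{x_{m+1}^2-2\ell x_{m+1}-\ell t}{\ell+t}\Big)_+\Big(1+\frac t\ell\Big)^{-1/2}\omega_a(t)\,dt$$
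is a positive multiple of $E_{(\ell a,\ell^2)}(x-\ell e_{m+1})$. Its integrand is at most $|x|^2\omega_a/t$, and it tends to $F_a$ as $\ell\to\infty$. So $F_a$ is a global solution. The case $a_1=0$ follows by letting $a_1\downarrow0$.
\end{pf}

If $a_1=0$, the measure $\mu$ is carried by $\{x_1=0\}$, so adding $bx_1^2$ with $b\ge0$ gives another solution. Hence all functions listed in Theorem \ref{main} are global solutions. A change of the variable $t$ shows that the list is invariant under $v\mapsto\lambda^{-2}v(\lambda\,\cdot)$.

If $a_1>0$ and $x_0$ is a boundary point of the contact set, the substitution $t=r\theta$ shows that $v=E_a$ or $v=F_a$ satisfies
\begin{equation}\label{edge}
r^{-1-s}v(x_0+rx)\to b\,(x\cdot e)_+^{1+s}\ \text{ as }r\to0,\qquad v(x_0+x)\le C|x|^{1+s}.
\end{equation}
Here $b>0$ and $e$ is the outer normal. Passing to the limit in $(-\Delta)^sE_a$, we also see that for $s<2$
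\begin{equation}\label{LU}
L\,(x_n)_+^{1+s}=c\,|x_n|^{1-s}\mathbf 1_{\{x_n<0\}},\qquad c>0 .
\end{equation}

\begin{lemma}\label{onto}
Let $m>2s-2$ and $p_1,\dots,p_m>0$. After permuting the coordinates, there are an admissible $a$ and $b\ge0$ with $ba_1=0$ such that $\sum p_ix_i^2=\sum J_i(a)x_i^2+bx_1^2$.
\end{lemma}
\begin{pf}
The function $\Phi(a)=2\int_0^\infty(\omega_a-\omega_{(1,\dots,1)})\,dt$ maps $[0,\infty)^m$ to $(-\infty,\infty]$. It is convex and lower semicontinuous, and its right partial derivatives are $-J_i$. Since $J_i(\ell,\dots,\ell)=C\ell^{s-1-m/2}\to0$ as $\ell\to\infty$, and $\Phi$ decreases in each variable, we have $\Phi(a)\ge-o(|a|)$. So $\Phi(a)+\sum p_ia_i$ attains its minimum.

At a minimizer $J_i(a)\le p_i$, with equality if $a_i>0$. If exactly $l\ge1$ of the $a_i$ vanish, the finiteness of the corresponding $J_i$ forces $l<2s-2$. Hence $l=1$ and $s>3/2$.
\end{pf}

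\section{The quadratic part of a global solution}\label{quadratic}

For a finite measure $\nu$ on $\R^n\setminus\{0\}$ we define
$$T(r)=\nu(\{|y|>r\}),\qquad\vartheta(r)=\int\min\Big(\frac{|y|}r,\frac r{|y|}\Big)d\nu,\qquad\Theta(r)=\int\min\Big(\frac{|y|}r,1\Big)d\nu .$$
Thus $\vartheta(r)$ measures the mass near the scale $r$. The function $\Theta$ decreases to $0$, and $T\le\Theta\le T+\vartheta$.

A global solution with quadratic growth and $\mu=0$ is a polynomial. In the other case we have the following.

\begin{lemma}\label{first}
Let $v$ be a global solution with quadratic growth and $0\in\supp\mu$. Then $\nu$ is finite, and $\mu$ gives no mass to affine subspaces of dimension at most $d$. There is a quadratic form $P(x)=\frac12Ax\cdot x\ge0$ such that
\begin{equation}\label{global}
v(x)=P(x)+\int K(x,y)\,d\mu(y),\qquad\|v-P\|_R\le CR^2\Theta(R)\quad\text{for all }R>0 .
\end{equation}
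Moreover $\dim\ker A<d$, that is, $\operatorname{rank}A>2s-2$.
\end{lemma}
\begin{pf}
Apply Lemma \ref{c11} to $R^{-2}v(R\,\cdot)$ and let $R\to\infty$. This gives $\sup_x\int|x-y|^{-d}d\mu(y)<\infty$, so $\nu$ is finite. Integrating this bound over balls in an affine subspace of dimension at most $d$ shows that the subspace is $\mu$-null.

Treating $|y|\ge2R$ and $|y|<2R$ separately, we find
$$\|K(\cdot,y)\|_R\le CR^2|y|^{-d}\min(|y|/R,1).$$
So $v_0=\int K(\cdot,y)d\mu(y)$ satisfies $\|v_0\|_R\le CR^2\Theta(R)$ and $Lv_0=\mu$. Then $P=v-v_0$ is a polynomial with $\|P\|_R\le CR^2$ for all $R>0$. Hence it is a quadratic form, and $P=\lim R^{-2}v(R\,\cdot)\ge0$.

Let $k=\dim\ker A$, and let $y'$ be the projection of $y$ on $\ker A$. As in Lemma \ref{c11}, $D^2v(0)=A+\int D^2\phi\,d\mu$. This matrix is nonnegative, and its trace over $\ker A$ is
$$-\int\big(k-d\,|y'|^2/|y|^2\big)\,d\nu .$$
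If $k\ge d$, it follows that $k=d$ and that $\mu$ is carried by $\ker A$. This has just been excluded.
\end{pf}

The next lemma says that $\nu$ cannot be spread thinly over many scales. It is here that the bound on the rank is used.

\begin{lemma}\label{mass}
Let $P(x)=\frac12Ax\cdot x\ge0$ with $k=\dim\ker A<d$. There are $\delta_0,C>0$, depending only on $A$, $n$, $s$, with the following property. Let $\nu=|y|^{-d}\mu$ be a finite nonnegative measure on $\R^n\setminus\{0\}$, let $\eta\ge0$, and suppose that
\begin{equation}\label{below}
P(x)+\int K(x,y)\,d\mu(y)\le\eta|x|^2\qquad\text{for $\mu$-a.e.\ }x .
\end{equation}
If $T(r)\le\delta_0$, then $T(r)\le C\big(\eta+\sup_{\rho\ge r}\vartheta(\rho)\big)$.
\end{lemma}
\begin{pf}
Let $\iota(x,y)$ be $1$, $\frac12$ or $0$ according as $|y|>|x|$, $|y|=|x|$ or $|y|<|x|$. Taylor's formula for $|y|\ge2|x|$, and $\phi\ge0$ for $|y|<2|x|$, give
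\begin{equation}\label{Klow}
\frac{|y|^dK(x,y)}{|x|^2}\ge\frac{\iota(x,y)}2\big(d(\hat x\cdot\hat y)^2-1\big)-C\min\Big(\frac{|x|}{|y|},\frac{|y|}{|x|}\Big).
\end{equation}
Put $T=T(r)$ and $B=\int_{|y|>r}\hat y\otimes\hat y\,d\nu$, so that $\tr B=T$. Divide \eqref{below} by $|x|^2$, integrate over $|x|>r$ with respect to $\nu$, and symmetrize in $x$ and $y$. The result is
$$2\tr(AB)+d\tr(B^2)-T^2\le CT\big(\eta+\sup_{\rho\ge r}\vartheta(\rho)\big).$$
Let $\lambda$ be the least positive eigenvalue of $A$, let $b$ be the trace of $B$ over $(\ker A)^\perp$, and let $k'=\max(k,1)<d$. Then $\tr(AB)\ge\lambda b$ and $\tr(B^2)\ge(T-b)^2/k'$. The left-hand side is therefore at least
$$(d/k'-1)T^2+2b(\lambda-dT).$$
We conclude by taking $\delta_0=\lambda/d$.
\end{pf}

\section{The limit problem}\label{limit}

In this section we fix $P(x)=\frac12Ax\cdot x\ge0$ of rank $m>2s-2$. We write
$$\Pi=\ker A,\qquad k=n-m,\qquad x=(x',x'')\in\Pi\times\Pi^\perp,\qquad\tau=(s-m/2)_+\in[0,1).$$
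For a unit vector $e\in\Pi$ let $r=((x\cdot e)^2+|x''|^2)^{1/2}$, and define
$$H_0(x)=-|x''|^{2\tau},\qquad H_e(x)=(r+x\cdot e)^\tau\,(x\cdot e-\tau r).$$
For $\tau=0$ this means $H_0=-1$ and $H_e=x\cdot e$. These functions are homogeneous of degrees $2\tau$ and $1+\tau$. Let $\cH$ be the set of positive multiples of $H_0$ and of the functions $H_e(\cdot-te)$, $t\ge0$.

\subsection{A thin obstacle problem}

Suppose that $\tau>0$, and let $\cD=\operatorname{div}(|y|^{1-2\tau}\nabla\,\cdot\,)$ on $\Pi\times\R$. We identify a function $G(x',y)$ that is even in $y$ with the function $G(x',|x''|)$ on $\R^n$. Since $2-d=2\tau-k$, the kernel $\phi$ then becomes a positive multiple of the fundamental solution of $-\cD$ \cite{CS}.

A solution of the \emph{thin obstacle problem} is an even function $G\in H^1_{\rm loc}(\Pi\times\R,|y|^{1-2\tau})$ such that $G\ge0$ on $\Pi$, $-\cD G$ is a nonnegative measure on $\Pi$, and $G\,\cD G=0$. We use the following facts from \cite{CS,CSS}.
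\begin{enumerate}[(T1)]
\item Solutions are continuous.
\item Almgren's frequency of a nonzero solution, centered at a point of $\Pi$, is nondecreasing in the radius. It is constant only if the solution is homogeneous about that point. If its limit at infinity is finite, that limit is the degree of a nonzero homogeneous solution.
\item At a boundary point of $\{G=0\}\cap\Pi$ in $\Pi$, the frequency is at least $1+\tau$.
\item A nonzero homogeneous solution with degree in $[1+\tau,2)$ is a positive multiple of some $H_e$.
\end{enumerate}
If $|G|$ is a subsolution of $\cD$, as it is for these solutions, then
\begin{equation}\label{sup}
\sup_{B_\rho}|G|\le C\|G\|_{2\rho}.
\end{equation}
Indeed, by the local maximum principle \cite{FKS} the supremum is bounded by the $L^p(|y|^{1-2\tau})$ mean for every $p>0$. For small $p$, H\"older's inequality bounds this mean by $\|G\|_{2\rho}$.

\begin{lemma}\label{reduce}
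Let $g$ satisfy \eqref{Hs} with $0<\gamma\le2$, and let $Lg$ be supported in $\Pi$. If $\tau=0$, then $g$ is a polynomial. If $\tau>0$, then $g=G+Q$, where $Q$ is a polynomial of degree at most $\gamma$ that vanishes on $\Pi$, and $G\in H^1_{\rm loc}(|y|^{1-2\tau})$ is even. Moreover, $G$ and $g$ have the same trace on $\Pi$, and $-\cD G=c\,Lg$ as distributions on $\Pi$, with $c>0$.
\end{lemma}
\begin{pf}
Locally $Lg=\sum_\beta\lambda_\beta\otimes\partial^\beta\delta_{x''=0}$, and $Lg\in H^{-s}_{\rm loc}$. The integral $\int|\xi''|^{2|\beta|}(1+|\xi|^2)^{-s}d\xi''$ is finite only if $\beta=0$ and $\tau>0$, and then it equals $c(1+|\xi'|^2)^{-\tau}$. Hence $Lg=0$ if $\tau=0$. If $\tau>0$, then $Lg$ is a distribution on $\Pi$ of class $H^{-\tau}_{\rm loc}$.

In the latter case take a dyadic partition of unity $\{\zeta_j\}_{j\ge0}$, with $\zeta_j$ supported in $B_{2^{j+1}}\setminus B_{2^{j-1}}$ for $j\ge1$. The potential $u_j=\phi*(\zeta_jLg)$ depends only on $(x',|x''|)$. It is the Caffarelli--Silvestre extension of its trace, it has finite weighted energy, and $-\cD u_j=c\,\zeta_jLg$. By \eqref{Hs} and scaling, for $j\ge1$,
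$$\|u_j\|_\rho\le C2^{j\gamma}\ \text{ for }\rho\ge2^{j-2},\qquad|D^lu_j|\le C_l2^{j(\gamma-l)}\ \text{ in }B_{2^{j-2}} .$$
For $j\ge1$ subtract from $u_j$ its Taylor polynomial of degree $\lfloor\gamma\rfloor$ at $0$, which is even and annihilated by $\cD$. The sum over $j$ then converges to a function $G$ that has growth $\gamma+\eps$ for every $\eps>0$, and $LG=Lg$. So $Q=g-G$ is a polynomial of degree at most $\gamma$.

Finally, $Q|_\Pi$ has an even polynomial extension of the same degree that is annihilated by $\cD$. We move this extension from $Q$ to $G$.
\end{pf}

\subsection{Limits of solutions and of their differences}

Since $P$ is itself a global solution, \eqref{mono} and \eqref{Hs} apply to $v-P$.

\begin{lemma}\label{compact}
Let $v_j=P+\eps_jh_j$ be global solutions with $0<\eps_j\to0$. Suppose that the $h_j$ have growth $\gamma\le2$ and converge to $h$ in $L^1_w$.
\begin{enumerate}[i)]
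\item If $v_j(x_j)=0$ and $x_j\to x$, then $x\in\Pi$ and $h(x)\le0$. In particular, Lemma \ref{reduce} applies to $h$.
\item If $\tau>0$ and $h=G+Q$ as in that lemma, then $G$ solves the thin obstacle problem, and $h_j\to h$ strongly in $H^s_{\rm loc}$.
\item If $\gamma<2$ and $h(0)\le0$, then $h=H+p\cdot x''$ with $H\in\cH\cup\{0\}$.
\end{enumerate}
\end{lemma}
\begin{pf}
i) We have $h_j(x_j)=-P(x_j)/\eps_j\le0$, and $\liminf h_j(x_j)\ge h(x)>-\infty$ by \eqref{descent}. So $h(x)\le0$ and $P(x)=0$.

ii) The $h_j$ are nonnegative on $\Pi$ and converge weakly in $H^s_{\rm loc}$. As $s>m/2$, the trace of $h$ on $\Pi$ is nonnegative. The measure $Lh\ge0$ has locally finite energy, and $h\le0$ on its support by i). Hence $G$ solves the thin obstacle problem. By (T1), $h$ is continuous and vanishes on $\supp Lh$. Therefore
$$(h_j-h)\,L(h_j-h)=h_jLh_j-h\,Lh_j-h_jLh\le|h|\,Lh_j .$$
The measures on the right converge weakly to $|h|\,Lh=0$. Strong convergence follows from \eqref{cacc1}.

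iii) If $\tau=0$, then $h$ is affine and the claim is clear. Let $\tau>0$ and $G\not\equiv0$. Then $Q=p\cdot x''$ and $G(0)=0$, and \eqref{sup} gives $|G|\le C(1+|x|)^\gamma$.

If $G$ vanishes on all of $\Pi$, the estimates for tangential derivatives show that $G$ is affine in $x'$. The equation then gives $G=\ell(x')|y|^{2\tau}$ with $\ell$ affine. Since $\cD G\le0$, $\ell$ is a negative constant.

Otherwise $\{G=0\}\cap\Pi$ has a boundary point. By (T2) and (T3), the frequency centered there lies in $[1+\tau,\gamma]$. By (T4), its limit at infinity is $1+\tau$. So it is constant, and $G$ is a positive multiple of some $H_e(\cdot-te)$. Here $t\ge0$ because $G(0)=0$.
\end{pf}

We now linearize at $H=H_0$ or $H=H_e$. Let $\kappa$ be the degree of $H$. Let $Z_H$ be the linear span of the following homogeneous functions:
\begin{itemize}
\item $H$ itself;
\item the coordinates of $x''$, if $\kappa\ge1$;
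\item $\partial_eH$ and $(\theta\cdot x)\,\partial_eH$ for $\theta\in\Pi\cap e^\perp$, if $H=H_e$.
\end{itemize}
Note that $\partial_eH_e=(1-\tau^2)(r+x\cdot e)^\tau$.

\begin{lemma}\label{linear}
There is $\gamma_*\in(\kappa,2)$, with $\gamma_*<1$ if $\kappa<1$, for which the following holds. Let $v_j=P+\eps_jh_j$ be as in Lemma \ref{compact}, with $h=H$. Let $v_j+\delta_jg_j$ be global solutions too, with $0<\delta_j/\eps_j\to0$. If the $g_j$ have growth $\gamma_*$ and converge to $g$ in $L^1_w$, then $g\in Z_H$.
\end{lemma}
\begin{pf}
Lemma \ref{compact} i) applies to both sequences of solutions. So $Lg$ is supported in $\Sigma=\Pi\cap\{H\le0\}$. If $\tau=0$, then $g$ is a polynomial of degree at most $\gamma_*$, and hence $g\in Z_H$.

Let $\tau>0$ and write $g=G+p\cdot x''$ by Lemma \ref{reduce}. Here $p=0$ if $\gamma_*<1$. From \eqref{mono} and \eqref{cacc1},
$$\int_{B_R}|g_j|\,d(Lh_j)\le C_R\,\delta_j/\eps_j\to0 .$$
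Now $g_j\to g$ weakly in $H^s_{\rm loc}$, and $Lh_j\to LH$ strongly in $H^{-s}_{\rm loc}$. So $\langle LH,\varphi g\rangle=0$ for every test function $\varphi$. The measure $LH$ has a positive density in the relative interior of $\Sigma$. Hence the trace of $G$ vanishes on $\Sigma$, while $\cD G=0$ outside $\Sigma$.

Expand $G$ in the even eigenfunctions of the spherical part of $\cD$, with Dirichlet condition on the cone $\Sigma$. By \eqref{sup}, $G$ is a finite sum of homogeneous solutions of degree at most $\gamma_*$.

If $H=H_0$, then $|y|^{2\tau}$ is positive and so gives the first eigenfunction, which is simple. It suffices to take $\gamma_*$ below the degree of the next one.

Let $H=H_e$. Without the Dirichlet condition, the even homogeneous solutions are polynomials \cite{CSS}, and those of degree less than $2$ span a space of dimension $k+1$. By the min-max principle, the dimension with the Dirichlet condition is at most $k+1$. The functions $H$, $\partial_eH$ and $(\theta\cdot x)\partial_eH$ already span a space of this dimension. So $G\in Z_H$.
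\end{pf}

\section{Classification of global solutions}\label{classification}

\subsection{Behavior at infinity}

Let $v$ be a non-polynomial global solution with quadratic growth, translated so that $0\in\supp\mu$. Let $P$ be its quadratic part. By Lemma \ref{first}, the results of Section \ref{limit} are available.

\begin{lemma}\label{rate}
The function $v-P$ has growth $\gamma$ for some $\gamma<2$.
\end{lemma}
\begin{pf}
By \eqref{global}, it is enough to find an integer $j\ge2$ such that $\Theta(jr)\le\frac12\Theta(r)$ for all $r\ge j$. Suppose instead that $\Theta(jr_j)>\frac12\eps_j$, where $\eps_j=\Theta(r_j)$ and $r_j\ge j$. Lemma \ref{mass} with $\eta=0$ gives $\Theta(r)\le C\sup_{\rho\ge r}\vartheta(\rho)$ for large $r$. So there are $\rho_j\ge jr_j$ with $\vartheta(\rho_j)\ge c\,\eps_j$.

Write $\rho_j^{-2}v(\rho_j\,\cdot)=P+\eps_jh_j$. By \eqref{global}, $\|h_j\|_\lambda\le C\lambda^2$ for $\lambda\ge1/j$. Hence $h_j\to h$, where
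$$\|h\|_\lambda\le C\lambda^2\quad\text{for all }\lambda>0,\qquad\int_{\R^n\setminus\{0\}}|y|^{-d}\,d(Lh)\le1 .$$
For $j\ge l\ge1$, the points outside the annulus $\rho_j/l\le|y|\le l\rho_j$ contribute at most $\eps_j/l$ to $\vartheta(\rho_j)$. Taking $l$ large, we see that $Lh\ne0$ on $\R^n\setminus\{0\}$.

If $\tau=0$ this contradicts Lemmas \ref{reduce} and \ref{compact}. If $\tau>0$, write $h=G+Q$. The part of $h$ that is even in $x''$ differs from $G$ by a quadratic form. So \eqref{sup} gives $|G|\le C|x|^2$ everywhere. The frequency of $G$ is then at least $2$ at zero and at most $2$ at infinity, and $G$ is homogeneous of degree $2$ by (T2). It follows that the measure $|y|^{-d}Lh$ on $\R^n\setminus\{0\}$ is invariant under dilations. This is impossible for a finite nonzero measure.
\end{pf}

Next we show that $v-P$ has only one kind of profile at infinity.

\begin{lemma}\label{type}
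For large $R$ there are points $z_R=o(R)$ and numbers $\eps_R>0$, continuous in $R$ and tending to $0$, such that the functions $h_R$ defined by
$$R^{-2}v(R\,\cdot+z_R)=P+\eps_Rh_R$$
have one of the following two properties.
\begin{description}
\item[Type $0$.] The $h_R$ have growth $\gamma$ for every $\gamma>2\tau$, and $h_R\to H_0$ as $R\to\infty$.
\item[Type $1$.] The $h_R$ have growth $\gamma$ for every $\gamma>1+\tau$, and each of their limits as $R\to\infty$ is of the form $H_e$.
\end{description}
\end{lemma}
\begin{pf}
\emph{Step 1: normalization.} Define $z_R\in\Pi^\perp$ by $\int_{B_R}(v-P(\cdot-z_R))\,x''dx=0$. This is a linear equation for $z_R$, and $|z_R|\le C\|v-P\|_R/R=o(R)$. Put
$$M(R)=\|v-P(\cdot-z_R)\|_R,\qquad g_R(x)=\frac{v(Rx)-P(Rx-z_R)}{M(R)} .$$
Here $M(R)>0$, since otherwise $\mu|_{B_R}$ would be carried by a translate of $\Pi$. By Lemma \ref{rate} we can fix $\gamma\in(1+\tau,2)$ with $M(R)=o(R^\gamma)$. The definition of $z_R$ gives
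\begin{equation}\label{centers}
|z_{\lambda R}-z_R|\le\frac{CM(R)}{\lambda^2R}\Big|\fint_{B_\lambda}g_R\,x''\Big| .
\end{equation}
In particular, $|z_{\lambda R}-z_R|\le CM(R)/R$ for $\frac12\le\lambda\le1$.

Call a sequence $R_j\to\infty$ \emph{good} if $M(\lambda R_j)\le C\lambda^\gamma M(R_j)$ for all $\lambda\ge1$. Summing the last bound over dyadic scales, and using $\gamma>1$, we see that the $g_{R_j}$ then have growth $\gamma$. We apply Lemma \ref{compact} to $R_j^{-2}v(R_j\cdot+z_{R_j})$, which vanishes at $-z_{R_j}/R_j\to0$. Since $\|g_R\|_1=1$ and $\int_{B_1}g_Rx''=0$, a subsequence of $g_{R_j}$ converges to some $H\in\cH$. As $H$ is even in $x''$, \eqref{centers} shows that
\begin{equation}\label{dilate}
\frac{M(\lambda R_j)}{M(R_j)}\to\|H\|_\lambda,\qquad g_{\lambda R_j}\to H^\lambda:=\frac{H(\lambda\,\cdot)}{\|H\|_\lambda},
\end{equation}
locally uniformly in $\lambda\in(0,\infty)$.

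\emph{Step 2: every sequence $R_j\to\infty$ is good.} Let $\rho_j$ maximize $\rho^{-\gamma}M(\rho)$ over $\rho\ge R_j$. The sequence $\rho_j$ is good; let $H$ be a corresponding limit. If $R_j/\rho_j\to0$, then \eqref{dilate} gives $\|H\|_\lambda\le\lambda^\gamma$ for all $\lambda>0$. This is impossible, because every $H\in\cH$ satisfies $\|H\|_\lambda\ge c\lambda^{1+\tau}$ for small $\lambda$. So $R_j/\rho_j$ is bounded below. By \eqref{dilate}, so is $M(R_j)/M(\rho_j)$, and hence $R_j$ is good.

\emph{Step 3: the two types do not alternate.} Let $\bar H_0=H_0/\|H_0\|_1$, and suppose that some limit of $g_R$ differs from $\bar H_0$. Let $D(R)$ be the distance in $L^1(B_1)$ from $g_R$ to the compact set $\mathcal C$ of the functions $H_e/\|H_e\|_1$. The function $D$ is continuous.

If $H$ is a positive multiple of $H_e(\cdot-te)$, then $H^\lambda$ approaches $\mathcal C$ as $\lambda\to\infty$. Hence $\liminf D=0$. On the other hand, if $H\in\cH\setminus\mathcal C$ and $\|H\|_1=1$, the explicit formulas show that no $H^\lambda$ lies in $\mathcal C$ and that $H^\lambda\to\bar H_0$ as $\lambda\to0$.

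Suppose that $\limsup D>0$. Choose $\eta>0$ smaller than both $\limsup D$ and $\dist(\bar H_0,\mathcal C)$. There are $R_j<R_j'$, tending to infinity, such that $D(R_j)\to0$, $D(R_j')=\eta$, and $D\le\eta$ in between. Let $g_{R_j'}\to H\notin\mathcal C$. Since no $H^\lambda$ lies in $\mathcal C$, \eqref{dilate} forces $R_j/R_j'\to0$. But then $\dist(H^\lambda,\mathcal C)\le\eta$ for all $\lambda\le1$, which contradicts $H^\lambda\to\bar H_0$. Thus $D(R)\to0$.

\emph{Step 4: growth.} By Step 3 and \eqref{dilate}, $M(\lambda R)/M(R)\to\lambda^\kappa$ locally uniformly, where $\kappa=2\tau$ or $\kappa=1+\tau$. So $M(\lambda R)\le C\lambda^{\gamma'}M(R)$ for every $\gamma'>\kappa$, all $\lambda\ge1$ and all large $R$. If $\kappa\ge1$, the $g_R$ have growth $\gamma'$ as in Step 1.

If $\kappa<1$, take $\gamma'<1$. Then \eqref{centers} gives $z_R\to z_\infty$ and $|z_R-z_\infty|\le CM(R)/R$. We replace $z_R$ by $z_\infty$, keeping $M(R)$. The new functions $g_R$ have growth $\gamma'$. Their limits differ from the old ones by linear functions, which must vanish because of this growth.

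In both cases we set $\eps_R=M(R)/(R^2\|H\|_1)$, with $H=H_0$ or $H=H_e$ according to the type.
\end{pf}

\subsection{Uniqueness}

By a \emph{symmetry} we mean a map $v\mapsto\lambda^{-2}v(\lambda O\cdot+y)$, where $\lambda>0$, $y\in\R^n$, and $O$ is orthogonal and equals the identity on $\Pi^\perp$. Symmetries preserve the class of global solutions with quadratic part $P$.

\begin{theorem}\label{unique}
Two non-polynomial global solutions $v_1,v_2$ with quadratic growth, with the same quadratic part and of the same type, differ by a symmetry.
\end{theorem}
\begin{pf}
\emph{Step 1: matching.} In Lemma \ref{type}, $\eps_R$ takes all small positive values. So there are $\eps_j\to0$ and images $V_{i,j}=P+\eps_jh_{i,j}$ of $v_i$ under symmetries, such that $h_{1,j}$ and $h_{2,j}$ converge to the same $H\in\{H_0,H_e\}$. Let $\kappa$ and $\gamma_*$ be as in Lemma \ref{linear}. The $h_{i,j}$ have some growth $\gamma'<\gamma_*$.

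For $\xi=(\lambda,t,\theta,z)\in\R\times\R\times(\Pi\cap e^\perp)\times\Pi^\perp$ near $\xi_0=(1,0,0,0)$, define $h_j^\xi$ by
$$\lambda^{-2}V_{2,j}(\lambda O_\theta x+te+\eps_jz)=P(x)+\eps_jh_j^\xi(x),\qquad O_\theta=\exp(e\otimes\theta-\theta\otimes e).$$
We omit $t$ and $\theta$ if $H=H_0$, and we omit $z$ if $\kappa<1$. As $j\to\infty$,
$$h_j^\xi\to H^\xi:=\lambda^{-2}H(\lambda O_\theta x+te)+\lambda^{-1}Az\cdot x$$
in $L^1_{\rm loc}$, uniformly in $\xi$. The derivatives of $H^\xi$ at $\xi_0$ are $(\kappa-2)H$, $\partial_eH$, $(\theta\cdot x)\partial_eH$ and $Az\cdot x$. So the differential of $\xi\mapsto H^\xi$ at $\xi_0$ is an isomorphism onto $Z_H$.

The elements of $Z_H$ are bounded on $B_1$, so the $L^2(B_1)$-projection onto $Z_H$ extends to $L^1(B_1)$. The projection of $H^\xi-H$ has a nondegenerate zero at $\xi_0$. By the stability of the Brouwer degree, the projection of $h_j^\xi-h_{1,j}$ has a zero $\xi_j\to\xi_0$. We replace $V_{2,j}$ by $P+\eps_jh_j^{\xi_j}$. Then $u_j=V_{1,j}-V_{2,j}$ satisfies
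\begin{equation}\label{orth}
\int_{B_1}u_j\,g=0\qquad\text{for all }g\in Z_H .
\end{equation}
Moreover, the functions $u_j/\eps_j$ have growth $\gamma'$ and tend to $0$ in $L^1_{\rm loc}$.

\emph{Step 2: $u_j\equiv0$ for some $j$.} Suppose not. Let $\rho_j$ maximize $\rho^{-\gamma_*}\|u_j\|_\rho$ over $\rho\ge1$, and write
$$\rho_j^{-2}u_j(\rho_j\,\cdot)=\delta_jg_j,\qquad\delta_j>0,\quad\|g_j\|_1=1 .$$
Then $\|g_j\|_\lambda\le\lambda^{\gamma_*}$ for $\lambda\ge1/\rho_j$. So $g_j\to g$ in $L^1_w$, with $\|g\|_1=1$.

If $\rho_j\to\rho<\infty$, then $\delta_j/\eps_j\to0$, and Lemma \ref{linear} gives $g(\cdot/\rho)\in Z_H$. By \eqref{orth}, $g=0$. This is a contradiction.

If $\rho_j\to\infty$, then
\begin{equation}\label{twosided}
\|g\|_\lambda\le\lambda^{\gamma_*}\qquad\text{for all }\lambda>0 .
\end{equation}
Each $V_{i,j}$ has the form $R^{-2}v_i(RO\cdot+y)$ with $R\to\infty$ and $y=o(R)$. Lemma \ref{type} at the radius $\rho_jR$ therefore gives
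$$\rho_j^{-2}V_{i,j}(\rho_j\,\cdot)=P(\cdot-z_{i,j})+\eps_{i,j}\tilde h_{i,j},$$
where $z_{i,j}\to0$, $\eps_{i,j}\to0$, and $\tilde h_{i,j}$ converges to a copy $\tilde H_i$ of $H$, possibly with a different vector $e$.

If $\delta_j/\eps_{i,j}\to0$ for $i=1$ or $i=2$, we translate by $z_{i,j}$ and obtain $g\in Z_{\tilde H_i}$ from Lemma \ref{linear}. Otherwise we may assume that both ratios $\eps_{i,j}/\delta_j$ converge, and then $g$ is a linear combination of $\tilde H_1$, $\tilde H_2$ and an affine function. In either case $g$ is a finite sum of homogeneous functions, none of degree $\gamma_*$. Letting $\lambda\to0$ and $\lambda\to\infty$ in \eqref{twosided} gives $g=0$, again a contradiction.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
The listed functions are solutions by Section \ref{explicit}. Conversely, let $v$ be a non-polynomial global solution with quadratic growth. Its quadratic part $P$ has rank $m>2s-2$. By Lemmas \ref{examples} and \ref{onto}, in suitable coordinates $P$ is also the quadratic part of $E_a+bx_1^2$ and, if $m<n$, of $F_a+bx_1^2$.

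The first of these is invariant under translations along $\Pi$, so it is of type $0$. The second is not invariant, so by Theorem \ref{unique} it is of type $1$. If $m=n$, only type $0$ occurs. By Theorem \ref{unique} again, $v$ is the image of one of these functions under a symmetry.
\end{pf}

\begin{pf}[Proof of Corollary \ref{convex}]
Suppose that the statement fails for solutions $v_j$ and points $x_j$, with $r_j=\dist(x_j,\Lambda_j)\to0$. Let $y_j$ be a nearest contact point. After the cut-off described in Section \ref{prelim}, the functions $r_j^{-2}v_j(y_j+r_jx)$ are at most $C|x|^2$ and form a blow-up sequence. Its limit is convex by Theorem \ref{main}. The points $(x_j-y_j)/r_j$ lie at distance $1$ from the rescaled contact sets, so the convergence is $C^2$ near their limit. This is a contradiction.
\end{pf}

\section{$C^{1,\alpha}$-regularity of flat free boundaries}\label{flat}

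In this section $1<s<2$. We improve flatness by linearization, a method used in the absence of a maximum principle by Andersson \cite{An} and Aleksanyan \cite{Al}. The first lemma allows us to do so with no assumption on the topology of the contact set. It relies on the positivity of the kernel of $L$ off the diagonal.

\begin{lemma}\label{holes}
Let $v_j$ be a blow-up sequence with limit $V\not\equiv0$. On every compact subset of the interior of $\{V=0\}$, we have $v_j=0$ for large $j$.
\end{lemma}
\begin{pf}
By translation and scaling, it suffices to assume $V=0$ in $B_4$ and to prove $v_j=0$ in $B_1$. Let $g=v_j\mathbf 1_{B_3}$. There is $\delta>0$ such that, for large $j$,
$$L(v_j-g)\ge c\int_{|y|>3}v_j\,|y|^{-n-2s}dy\ge\delta+\|f_j\|_\infty\qquad\text{in }B_2 .$$
Hence $g\,Lg\le-\delta g$ in $B_2$, and \eqref{cacc2} gives
$$\delta\,\|v_j\|_{L^1(B_r)}\le C(R-r)^{-C}\|v_j\|^2_{L^1(B_R)}\qquad\text{for }1\le r<R\le2 .$$
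So the numbers $Y_l=\|v_j\|_{L^1(B_{1+2^{-l}})}$ satisfy $Y_{l+1}\le C^{l+1}Y_l^2$. For large $j$, $Y_0$ is small enough to force $Y_l\to0$.
\end{pf}

The linearized problem has the following Liouville property.

\begin{lemma}\label{half}
Let $g\in H^s_{\rm loc}(\R^n)$ have growth $\gamma<2s$. If $g=0$ in $\{x_n<0\}$ and $Lg=0$ in $\{x_n>0\}$, then $g=\ell(x)\,(x_n)_+^s$ with $\ell$ affine.
\end{lemma}
\begin{pf}
Suppose first that $g$ depends only on $x_n$, so that we may work on the line. Let $D_\pm^\beta$ have symbol $(\pm i\xi)^\beta$. Then $L=cD_-^sD_+^s$, and $D_+^\beta$ preserves supports in right half-lines. For $\varphi\in C_0^\infty(0,\infty)$, the function $\psi=D_+^{2-s}\varphi$ is supported in $(0,\infty)$ and satisfies $\psi^{(l)}=O(x^{s-3-l})$. Cutting $\psi$ off at distance $R$ changes $\int g\,L\psi$ by $O(R^{\gamma-s-2})$, which tends to $0$. Hence $\int g\,D_-^s\varphi''=0$. This says that $D_+^{s+2}g$ is supported at the origin, so $g$ is a finite combination of the distributions $x_+^{s+1-l}$, $l\ge0$. Since $g\in H^s_{\rm loc}$, only $l=0$ and $l=1$ occur.

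In general, we may mollify $g$ in $x_1,\dots,x_{n-1}$. The function $\zeta^2g$ is an $H^s$ limit of test functions in $\{x_n>0\}$, so \eqref{cacc1} holds with $\pi=0$. The same is true for all tangential derivatives of $g$. By scaling, those of order $l$ have growth $\gamma-l$, and so they vanish when $\gamma-l<-n$. Thus $g$ is a polynomial in $x_1,\dots,x_{n-1}$.

Its nonzero tangential derivatives of top order $l$ are one-dimensional solutions. This forces $\gamma-l\ge s$, so $l\le1$. If $l=1$, these derivatives are multiples of $(x_n)_+^s$. The functions $x_i(x_n)_+^s$, $i<n$, are solutions, being rotational derivatives of $(x_n)_+^{1+s}$. Subtracting a combination of them leaves a one-dimensional solution.
\end{pf}

Recall that $\alpha=(s-1)/3$, and put $\gamma_1=1+s+\alpha$ and $\gamma_2=1+s+2\alpha<2s$. Write $U_{b,e,t}=b\,(x\cdot e-t)_+^{1+s}$.

\begin{lemma}\label{improve}
There are $\lambda\in(0,\frac12)$ and $C_0,\eps_0>0$ with the following property. Let $v\ge0$ on $\R^n$ be a solution in $B_{1/\eps_0}$ with $0\in\Gamma$. Suppose that $0<\eps\le\eps_0$, $\frac12\le b\le2$, $|t|\le1$, and
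$$\|f\|_\infty\le\eps_0\eps,\qquad\|v-U_{b,e,t}\|_\rho\le\eps\rho^{\gamma_2}\quad\text{for }\rho\ge1 .$$
Then there are $b',e',t'$ with $|b'-b|+|e'-e|\le C_0\eps$ and $|t'|\le\lambda$ such that
$$\|v-U_{b',e',t'}\|_{\lambda\rho}\le\eps\lambda^{\gamma_1}\rho^{\gamma_2}\quad\text{for }\rho\ge1 .$$
\end{lemma}
\begin{pf}
Consider $v_j$, $\eps_j$ and $U_j=U_{b_j,e_j,t_j}$ that satisfy the hypotheses with $\eps_0=1/j$. It suffices to verify the conclusion along a subsequence, with $\lambda$ and $C_0$ depending only on $n$ and $s$.

We may assume that $U_j$, and hence $v_j$, converges to some $U_{b,e,t}$. Since $0\in\Gamma(v_j)$, Lemma \ref{holes} and uniform convergence give $t=0$. The functions $g_j=(v_j-U_j)/\eps_j$ satisfy
$$g_jLg_j\le\frac{|g_j|}j-\frac{|g_j|\,LU_j}{\eps_j}\qquad\text{in }B_j .$$
By Lemma \ref{cacc}, $g_j\to g$ in $L^1_w$ and weakly in $H^s_{\rm loc}$, and $\int_{B_R}|g_j|\,LU_j\le C_R\eps_j$. By \eqref{LU}, $g=0$ in $\{x\cdot e<0\}$. Also $Lg=0$ in $\{x\cdot e>0\}$, since $v_j>0$ on compact subsets of this half-space for large $j$.

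By Lemma \ref{half}, $g=\ell\,(x\cdot e)_+^s$. The coefficients of $\ell$ are bounded because $\|g\|_1\le1$. Such a $g$ is a derivative of $U_{b,e,t}$ with respect to its parameters. So we can change the parameters of $U_j$ by at most $C_0\eps_j$ and obtain $U_j'$ with
$$\|v_j-U_j'\|_1=o(\eps_j),\qquad\|v_j-U_j'\|_r\le C_1\eps_jr^{\gamma_2}\quad\text{for }r\ge1 .$$
Choose $\lambda$ with $C_1\lambda^{\gamma_2-\gamma_1}\le1$. For large $j$, the first bound gives the conclusion when $\lambda\rho\le1$, and the second gives it when $\lambda\rho\ge1$. Finally $t_j'\to0$.
\end{pf}

\begin{theorem}\label{flatthm}
There is $\eps_1>0$ with the following property. Let $v\ge0$ on $\R^n$ be a solution in $B_{1/\eps_1}$ with
$$\|f\|_\infty\le\eps_1,\qquad\|v-(x_n)_+^{1+s}\|_\rho\le\eps_1\rho^{\gamma_2}\quad\text{for }\rho\ge1 .$$
Then every point of $\Gamma\cap B_1$ is regular.
\end{theorem}
\begin{pf}
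Let $z\in\Gamma\cap B_2$. If $\eps_1$ is small, then $|z_n|\le1$ by Lemma \ref{holes}, and Lemma \ref{improve} applies to $v(z+\cdot)$ with $\eps=C\eps_1$. We apply it repeatedly to $r^{-1-s}v(z+r\,\cdot)$, $r=\lambda^l$, with $\eps r^\alpha$ in place of $\eps$. This is allowed because $f$ is multiplied by $r^{s-1}\le r^\alpha$, and the total change of $b$ is at most $C\eps$. We obtain parameters $(b_l,e_l,t_l)$ with $|t_l|\le1$, and limits $b_z,e_z$, such that
$$\|r^{-1-s}v(z+r\,\cdot)-U_{b_l,e_l,t_l}\|_\rho\le\eps r^\alpha\rho^{\gamma_2}\ \ (\rho\ge1),\qquad|b_l-b_z|+|e_l-e_z|\le C\eps r^\alpha .$$
For $\frac12\le b\le2$ and $|t|\le2$, the map $(b,e,t)\mapsto U_{b,e,t}$ is bi-Lipschitz into $L^1(B_4)$. Comparing the approximations at $z$ and $z'$, with $\lambda r<|z-z'|\le r$, we get $|e_z-e_{z'}|\le C|z-z'|^\alpha$.

By Lemma \ref{holes}, $t_l\to0$ uniformly in $z$. Hence $r^{-1-s}v(z+r\,\cdot)-U_{b_z,e_z,0}\to0$ locally uniformly as $r\to0$, and uniformly in $z$. Using Lemma \ref{holes} once more, for each $\theta>0$ we find $r_\theta>0$ such that, in $B_{r_\theta}(z)$,
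$$v>0\ \text{ where }(x-z)\cdot e_z>\theta|x-z|,\qquad v=0\ \text{ where }(x-z)\cdot e_z<-\theta|x-z| .$$
It follows that $\{v>0\}$ is locally the region above a differentiable graph with normal $e_z$ at $z$. Since $e_z$ is H\"older continuous, the graph is $C^{1,\alpha}$.
\end{pf}

\section{Structure of the free boundary}\label{fb}

We now combine the classification with Theorem \ref{flatthm}.

\begin{lemma}\label{alternative}
Let $1<s<2$. Let $v_j$ be a blow-up sequence of growth $1+s$ with $0\in\Gamma(v_j)$, and suppose that its limit $V\not\equiv0$ has quadratic growth.
\begin{enumerate}[i)]
\item If $\{V=0\}$ has positive measure, then $0$ is regular for $v_j$ when $j$ is large.
\item If $s<3/2$ and $0$ is regular for no $v_j$, then $V$ is a quadratic form and
$$\sup_{0<|x|<1}|x|^{-2}|v_j(x)-V(x)|\to0 .$$
\end{enumerate}
\end{lemma}
\begin{pf}
i) By Theorem \ref{main}, up to a rigid motion $V$ is a multiple of $E_a$ or $F_a$ with $a_1>0$. By Lemma \ref{holes}, $0$ is a boundary point of its contact set. By \eqref{edge}, we can fix a small $r$ such that $b^{-1}r^{-1-s}V(r\,\cdot)$ satisfies, after a rotation, the hypotheses of Theorem \ref{flatthm} with $\eps_1/2$. Since $1+s<\gamma_2$, the same rescaling of $v_j$ satisfies them with $\eps_1$ for large $j$.

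ii) For $s<3/2$, every non-polynomial solution in Theorem \ref{main} has a contact set with interior. So $V$ is a polynomial by i). It is nonnegative and vanishes at $0$, and hence it is a quadratic form. Its kernel has dimension at most $n-1<d$.

Now $\mu_j\to0$ locally, and the remainders $\cR_j$ of Lemma \ref{rep} tend to $V$ in $C^2(B_1)$. By \eqref{taylor},
\begin{equation}\label{almost}
\Big|v_j(x)-V(x)-\int K(x,y)\chi\,d\mu_j(y)\Big|\le o(1)\,|x|^2\qquad\text{in }B_1 .
\end{equation}
For $|x|<1\le|y|$ we have $K(x,y)\ge-C|x|^2$ by \eqref{Klow}. So the restriction of $\mu_j$ to $B_1$ satisfies \eqref{below} with $P=V$ and some $\eta_j\to0$. Let $\nu_j$, $T_j$ and $\vartheta_j$ refer to this restriction. The total mass of $\nu_j$ is bounded by Lemma \ref{c11}.

We claim that $\sigma_j:=\sup_\rho\vartheta_j(\rho)\to0$. Otherwise there are $r_j$ such that $\nu_j(\{r_j/C<|y|<Cr_j\})\ge c$, and necessarily $r_j\to0$. Since $v_j\le C|x|^2$ in $B_1$, the functions $r_j^{-2}v_j(r_j\,\cdot)$ form a blow-up sequence of growth $1+s$. Its limit has quadratic growth and a nonzero measure $\mu$. It is therefore not a polynomial, and i) shows that $0$ is regular for $v_j$. This contradiction proves the claim.

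We have $T_j(1)=0$ and $T_j(r/2)\le T_j(r)+2\sigma_j$. For large $j$, Lemma \ref{mass} and induction on $l$ give $T_j(2^{-l})\le C(\eta_j+\sigma_j)$ for all $l$. So the total mass of $\nu_j$ tends to $0$. The conclusion follows from \eqref{small} and \eqref{almost}.
\end{pf}

In the two remaining proofs, solutions are cut off as in Section \ref{prelim}.

\medskip
\begin{pf}[Proof of Theorem \ref{thick}]
Suppose that the statement fails for solutions $v_j$ and radii $r_j\to0$. The functions $r_j^{-2}v_j(r_j\,\cdot)\le C|x|^2$ form a blow-up sequence. By uniform convergence, its limit is not zero and its contact set has measure at least $\delta|B_1|$. This contradicts Lemma \ref{alternative} i).
\end{pf}

\begin{pf}[Proof of Theorem \ref{structure}]
i) At a regular point, a suitable rescaling of $v$ satisfies the hypotheses of Theorem \ref{flatthm}. So the regular set is relatively open.

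Let $x_0$ be singular, and let $x_j\to x_0$ be free boundary points that are not regular. Take any $r_j\to0$ with $|x_j-x_0|/r_j\to0$. Then $r_j^{-2}v(x_j+r_jy)\to\frac12D^2v(x_0)y\cdot y$, and Lemma \ref{alternative} ii) gives
\begin{equation}\label{uniform}
\sup_{0<|y|<r_j}|y|^{-2}\Big|v(x_j+y)-\tfrac12D^2v(x_0)y\cdot y\Big|\to0 .
\end{equation}
In particular $D^2v(x_j)\to D^2v(x_0)$, and $x_j$ is singular for large $j$.

ii) Continuity has just been proved. By i), the set $S$ of singular points in a small closed ball about $x_0$ is compact. In \eqref{uniform}, $r_j$ may tend to $0$ as slowly as we wish. Hence the Taylor expansion of $v$ holds uniformly on $S$. Since $v=0$ on $S$ and $D^2v\ge0$ there, we get $D^2v(x)(y-x)=o(|y-x|)$ uniformly for $x,y\in S$.

We finish as in \cite{C2}. By Whitney's extension theorem there is $W\in C^2(\R^n)$ with $\nabla W=0$ and $D^2W=D^2v$ on $S$. The implicit function theorem, applied to the components of $\nabla W$ in the range of $D^2v(x_0)$, gives the required manifold.

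iii) Suppose that no such $\alpha_0$ exists, and take $\alpha_j\downarrow0$ with $\alpha_j<s-1$. For each $j$ there is a solution $w_j$, with a non-singular free boundary point at $0$, such that
$$\Psi_j(r)=r^{-2-\alpha_j}\sup_{B_r}w_j$$
is unbounded as $r\to0$. This point cannot be regular. There are arbitrarily small $r$ with $\Psi_j(r)=\max_{\rho\ge r}\Psi_j(\rho)\ge1$. For such $r$, put $v_j=w_j(r\,\cdot)/\sup_{B_r}w_j$. Then
$$\sup_{B_1}v_j=1,\qquad\sup_{B_\rho}v_j\le\rho^{2+\alpha_j}\quad\text{for }\rho\ge1,$$
and the right-hand side of the equation for $v_j$ is $O(r^{2s-2-\alpha_j})$.

Choosing $r$ small enough for each $j$, we obtain a blow-up sequence whose limit is nonzero and has quadratic growth. By Lemma \ref{alternative} ii), $D^2v_j(0)\ne0$ for large $j$. Thus $0$ is singular for $w_j$, which is a contradiction.
\end{pf}

\end{document}
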